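\documentclass[11pt]{amsart}

\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}

\title[A quasi-polynomial bound for Erd\H{o}s 787]{A quasi-polynomial bound for the Erd\H{o}s--Moser pairwise-sums problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\phi(n)$ be the largest integer such that every set $A$ of $n$ real numbers has a subset $B$ of size $\phi(n)$ with $b+b'\notin A$ for all distinct $b,b'\in B$. We prove that
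\[
  \phi(n)\geq \exp\bigl((\log n)^c\bigr)
\]
for an absolute constant $c>0$ and all large $n$. The best bounds in the literature have the form $(\log n)^{1+c}$. Ruzsa's construction gives $\phi(n)\leq\exp(O(\sqrt{\log n}))$, so $\log\phi(n)=(\log n)^{\Theta(1)}$. This settles the Erd\H{o}s--Moser problem (Erd\H{o}s Problem 787) up to the value of the exponent.
\end{abstract}

\maketitle

\section{Introduction}

For a finite set $A\subseteq\R$, the \emph{sum graph} of $A$ has vertex set $A$, with distinct $a,b$ adjacent when $a+b\in A$. An independent set of this graph is called \emph{sum-avoiding} in $A$. Let $\phi(n)$ be the largest integer such that every $A$ of size $n$ has a sum-avoiding subset of size $\phi(n)$.

Erd\H{o}s asked about both the cliques and the independent sets of this graph. The question on cliques is the Erd\H{o}s--S\'os problem, for which Cipollini \cite{Cip} recently showed that $\frac58N+O(1)$ elements of $\{1,\ldots,N\}$ force a triangle. We consider the question on independent sets, posed by Erd\H{o}s and Moser \cite{Erd}: how fast does $\phi(n)$ grow?

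Choi \cite{Choi} proved $\phi(n)\geq\log_2n$. Sudakov, Szemer\'edi and Vu \cite{SSV} showed that $\phi(n)/\log n\to\infty$, and Dousse \cite{Dou} and Shao \cite{Shao} improved the rate. Sanders \cite{SanEM} obtained $\phi(n)\geq(\log n)^{1+c}$ for some $c>0$. Beker \cite{Bek} gave another proof, valid for every $c<1/68$, and this range was extended to $c<1/36$ in \cite{Zhi}. In the other direction, Ruzsa \cite{Ruz} proved
\[
  \phi(n)\leq\exp\bigl(O(\sqrt{\log n})\bigr).
\]
We show that the upper bound has the correct shape.

\begin{theorem}\label{thm:main}
There is a constant $c>0$ such that every sufficiently large finite set $A\subseteq\R$ has a sum-avoiding subset of size at least
\[
  \exp\bigl((\log|A|)^c\bigr).
\]
\end{theorem}

The proof gives $c=10^{-4}$, which we have not tried to optimize. It rests on a statement about midpoints. Let $N$ be odd. We call a sequence $A_0,\ldots,A_m\subseteq\Z/N\Z$ a \emph{$k$-chain of length $m$} if, for each $i<m$, any $k$ distinct elements of $A_i$ include two, $x\neq y$, with $(x+y)/2\in A_{i+1}$.

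\begin{theorem}\label{thm:chain}
Let $k$ be sufficiently large, and let $N$ be odd with $(\log k)^{9001}\leq\log N\leq k$. If $A_0,\ldots,A_m\subseteq\Z/N\Z$ is a $k$-chain with $m\leq k$ and $|A_0|\geq N/k$, then $A_m\neq\varnothing$.
\end{theorem}

An argument which passes to a smaller Bohr set at every layer needs $\log N\gg m$. We instead halve the chain $O(\log k)$ times. At each stage the first layer is dense, and the last layer is almost covered by sparse structured sets, which we call containers. There may be too many containers to avoid by passing to a Bohr set, so we keep them and control a weighted count of them. The main step is Lemma~\ref{lem:halving}. A random choice of thresholds there shows that one half of the chain is again in this position, with only a slightly larger weighted count.

Theorem~\ref{thm:chain} is proved from first principles. To deduce Theorem~\ref{thm:main} we quote three standard results on sumsets, stated in Section~\ref{sec:lower}. Logarithms are natural unless a base is shown, and implied constants are absolute.

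\begin{remark}[Sources of the method]
The reduction to midpoints in successive dilates of a structured set goes back to \cite{SSV}; see also \cite{SanEM}. Section~\ref{sec:smoothing} adapts known tools. These are the almost-periodicity method of Croot and Sisask \cite{CS}, combined with Chang's lemma \cite{Chang} as in \cite{SanBR,SS}; the sifting and positivity arguments of Kelley and Meka \cite{KM,BS,KLM}; and a decomposition in the spirit of \cite{AFKLM}. We include proofs because we need bounds which do not depend on the rank of the ambient Bohr set. Exponentially smoothed Bohr sets appear in \cite{Green}. In Section~\ref{sec:halving}, the random thresholds are related to the sampling arguments of \cite{ClS}, and the use of random subset sums to \cite{ER}.
\end{remark}

\section{The smoothing lemma}\label{sec:smoothing}

Let $G=\Z/N\Z$ and $\eps=10^{-4}$. In this section $r$ is a sufficiently large integer with $\log N\leq e^r$. For $x\in G$, let $\|x\|$ be the distance from $x/N$ to the nearest integer, and put $\chi(x)=e^{2\pi ix/N}$. For a measure $\mu$ and a function $f$ on $G$, write
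\[
  \mu(f)=\sum_x\mu(x)f(x),\qquad
  T_\mu f(x)=\sum_t\mu(t)f(x+t),\qquad
  \widehat\mu(\theta)=\sum_x\mu(x)\chi(\theta x).
\]
Two measures are \emph{$\eta$-close} if their $\ell^1$ distance is at most $\eta$.

A \emph{gauge} is a finite, possibly empty, sum
\[
  g(x)=\sum_ia_i\|\theta_ix\|,\qquad a_i\geq1,\quad\theta_i\in G.
\]
It is even and subadditive. Its \emph{Bohr measure} $\beta_g$ is the probability measure proportional to $e^{-g}$. Let $\cR_d(g)$ be the set of gauges $\omega g+h$, where $1\leq\omega\leq e^d$ and $h$ is a gauge with at most $d$ terms and with coefficients at most $e^d$. This set is compact, and $g'\in\cR_d(g)$ implies $\cR_{d'}(g')\subseteq\cR_{d+d'}(g)$. Define
\[
  \cM_{g,d}f=\max\{T_{\beta_{g'}}f(x):g'\in\cR_d(g),\ x\in G\}.
\]

\begin{lemma}\label{lem:bohr}
Let $g,g'$ and $h=\sum_i a_i\|\theta_i\,\cdot\|$ be gauges.
\begin{enumerate}[label=\textup{(\roman*)}]
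\item One has $\beta_g(x+t)\leq e^{g(t)}\beta_g(x)$, and $\beta_g$ is $2g(t)$-close to its translate by $t$.
\item If $g'\geq\omega g$ with $\omega>0$, then $\beta_{g'}(g)\leq(\log N)/\omega$.
\item One has $\widehat{\beta_g}\geq0$ and $\beta_{g+h}\leq\bigl(\prod_i2a_i\bigr)\beta_g$.
\end{enumerate}
\end{lemma}

\begin{proof}
Subadditivity gives the first part of (i), and hence $\sum_x(\beta_g(x)-\beta_g(x+t))_+\leq1-e^{-g(t)}$. For (ii), note that $\sum_xe^{-g'(x)}\geq1$. Thus $g'\leq\log(1/\beta_{g'})$, so $\beta_{g'}(g')$ is at most the entropy of $\beta_{g'}$, which is at most $\log N$.

The function $e^{-a|y|}$ on $[-\frac12,\frac12]$ has Fourier coefficients
\[
  \frac{2a(1-(-1)^je^{-a/2})}{a^2+4\pi^2j^2}>0,
\]
and for $a\geq1$ the coefficient at $j=0$ is at least $1/(2a)$. Multiplying these expansions gives first $\widehat{\beta_g}\geq0$, and then $\beta_g(e^{-h})\geq\prod_i(2a_i)^{-1}$. This proves (iii).
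\end{proof}

In particular, if $x\sim\beta_g$ and $t$ is independent of $x$, then the law of $x+t$ is $2\E g(t)$-close to $\beta_g$. We use this together with (ii) without further comment.

\begin{lemma}[Almost-periodicity]\label{lem:ap}
If $\mu,\nu\leq e^r\beta_g$ are probability measures and $f:G\to[0,1]$, then
\[
  \mu*\nu(f)\leq\cM_{g,r^9}f+O(1/r).
\]
\end{lemma}

\begin{proof}
Put $\beta=\beta_g$, $\Phi=T_{\mu*\nu}f$, $\ell=r^6$, $\omega=e^{r^8}$ and $\beta'=\beta_{\omega g}$. Call $(x_1,\ldots,x_\ell)$ \emph{good} if
\[
  \Bigl|\frac1\ell\sum_if(x_i+w)-T_\mu f(w)\Bigr|\leq r^{-2}
\]
for all $w$ outside a set of $\beta$-measure at most $e^{-2r}$. By the inequalities of Hoeffding and Markov, the good tuples have $\mu^\ell$-measure at least $\frac12$, and so $\beta^\ell$-measure at least $\frac12e^{-r^7}$. Translate all coordinates by $t\sim\beta'$ and average. This gives a tuple $(x_i)$ and a set $X$ with $\beta'(X)\geq e^{-2r^7}$ such that $(x_i+t)$ is good and $g(t)\leq r^{-2}$ for every $t\in X$.

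Let $t,t'\in X$, $g(v)\leq\frac12$ and $y\sim\nu$. Outside an event of probability $2e^{1-r}$, both $T_\mu f(y+v)$ and $T_\mu f(y+v+t-t')$ are within $r^{-2}$ of $\frac1\ell\sum_if(x_i+t+y+v)$. Hence
\[
  |\Phi(v+t-t')-\Phi(v)|\leq3r^{-2}.
\]
Let $\pi$ be $\beta'$ conditioned on $X$, and let $\tau$ be the law of $\sum_{i\leq r}(t_i-t_i')$ for independent $t_i,t_i'\sim\pi$. Then $g\leq2/r$ on the support of $\tau$, and
\begin{equation}\label{eq:tau}
  |\tau(\Phi)-\Phi(0)|\leq3/r.
\end{equation}

Let $\Delta=\{\theta:|\widehat\pi(\theta)|\geq\frac12\}$. For $\theta\in\Delta$, choose $|\zeta_\theta|=1$ so that $\psi_\theta(t)=\operatorname{Re}(\zeta_\theta\chi(\theta t))$ satisfies $\pi(\psi_\theta)\geq\frac12$. Start with $P=1$. As long as some $\theta\in\Delta$ has $\beta'(P\psi_\theta)\leq\beta'(P)/8$, multiply $P$ by $1+\psi_\theta/4$. After $j$ steps, Jensen's inequality and the bound $\log(1+u)\geq u-u^2$ for $|u|\leq\frac14$ give
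\[
  \beta'(X)e^{j/16}\leq\beta'(P)\leq e^{j/32}.
\]
So the process stops, having used $\theta_1,\ldots,\theta_j$ with $j\leq64r^7$. Every $\theta\in\Delta$ then has $\beta'(P\psi_\theta)>(3/4)^j/8$. The Fourier coefficients of $P$ have absolute sum at most $(5/4)^j$. Therefore $\widehat{\beta'}(\theta+\theta')\geq1/\omega$ for some combination $\theta'$ of the $\theta_i$ with coefficients $0,\pm1$. By Lemma~\ref{lem:bohr}(i), this implies $|1-\chi((\theta+\theta')w)|\leq2\omega^2g(w)$ for all $w$. Put
\[
  g'=\omega^4\Bigl(g+\sum_i\|\theta_i\,\cdot\|\Bigr)\in\cR_{r^9}(g).
\]
Then $|1-\chi(\theta w)|\leq g'(w)/\omega$ for $\theta\in\Delta$, and so $|1-\widehat{\beta_{g'}}(\theta)|\leq e^r/\omega$. Since $\widehat\tau=|\widehat\pi|^{2r}$, it follows that
\begin{equation}\label{eq:fourier}
  |\widehat\tau(\theta)(1-\widehat{\beta_{g'}}(\theta))|\leq4^{-r}\qquad\text{for all }\theta\in G.
\end{equation}

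Finally, define
\[
  \Phi'(v)=\sum_x\frac{\mu(x)}{\sqrt{\beta(x)}}\,\sqrt{\beta(x+v)}\,T_\nu f(x+v).
\]
By Parseval and Cauchy--Schwarz, the Fourier coefficients of $\Phi'$ have absolute sum at most $e^{r/2}$. Thus $|\Phi'|\leq e^{r/2}$, and \eqref{eq:fourier} gives $|\tau*\beta_{g'}(\Phi')-\tau(\Phi')|\leq e^{r/2}4^{-r}$. Also $|\Phi'(v)-\Phi(v)|\leq g(v)$ whenever $g(v)\leq1$, and $g\leq3/r$ outside a set of $\tau*\beta_{g'}$-measure $e^{-r}$. With \eqref{eq:tau}, this gives $\Phi(0)\leq\tau*\beta_{g'}(\Phi)+O(1/r)$. The quantity $\tau*\beta_{g'}(\Phi)$ is an average of values of $T_{\beta_{g'}}f$, so the lemma follows.
\end{proof}

Call $f$ \emph{$(g,r)$-spread} if
\[
  0\leq f\leq e^r,\qquad\cM_{g,r^{30}}f\leq1+\eps,\qquad\beta_g(f)\geq1-10\eps.
\]

\begin{lemma}[Mixing]\label{lem:mixing}
Let $f$ be $(g,r)$-spread, let $h:G\to\R$, and put $\omega=e^{r^4}$. For independent $s,t\sim\beta_{\omega g}$, let
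\[
  \Psi(s,t)=\E_{u\sim\beta_g}h(u+s)f(u+t).
\]
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $h$ is $(g,r)$-spread, then $\PP(|\Psi-1|>\frac12)\leq e^{-10r}$.
\item If $0\leq h\leq1$ and $\beta_g(h)\leq\gamma$, where $\gamma\geq e^{-r}$, then $\PP(\Psi>8\sqrt\gamma)\leq e^{-10r}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\beta=\beta_g$, $\beta'=\beta_{\omega g}$ and $K_h(s,t)=\E_{u\sim\beta}h(u+s)h(u+t)$. Norms are taken with respect to $s,t$. The event $\max(g(s),g(t))>e^{-3r}$ has probability at most $2e^{4r-r^4}$, so its indicator has $L^q$ norm at most $e^{-4r}$ for every $q\leq r^2$. In particular, for such $q$,
\begin{equation}\label{eq:rows}
  \|T_\beta f(t)-1\|_q\leq11\eps.
\end{equation}

We claim that, for $q=r^2$,
\begin{equation}\label{eq:sift}
  \|K_f\|_q\leq1+5\eps.
\end{equation}
Let $F(v)=K_f(v,0)$ and $S=\{F\geq1+3\eps\}$. Since $|K_f(s,t)-F(s-t)|\leq2e^{2r}g(t)$, we have $\|K_f1_{s-t\notin S}\|_q\leq1+4\eps$. If \eqref{eq:sift} fails, then
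\[
  \E K_f^q>r\bigl(1+\E K_f^q1_{s-t\notin S}\bigr).
\]
Expanding the powers gives $u_1,\ldots,u_q$ for which $a(s)=\prod_if(u_i+s)$ satisfies
\[
  \beta'(a)^2>r\bigl(1+\E\,a(s)a(t)1_{s-t\notin S}\bigr).
\]
The probability measure $\mu=a\beta'/\beta'(a)$ is at most $e^{r^3}\beta'$, and the difference of two independent samples from $\mu$ lies in $S$ with probability at least $1-1/r$. Apply Lemma~\ref{lem:ap}, with parameter $r^3$, to $\mu$ and its reflection. This gives $g'\in\cR_{r^{30}}(g)$ and $x$ with $T_{\beta_{g'}}1_S(x)\geq1-O(1/r)$. Then
\[
  (1+3\eps)(1-O(1/r))\leq T_{\beta_{g'}}F(x)=\E_{u\sim\beta}f(u)T_{\beta_{g'}}f(u+x)\leq(1+\eps)^2,
\]
which is false for large $r$. This proves \eqref{eq:sift}.

Let $p=10r$. Expanding $\E\Psi^p$ and applying Cauchy--Schwarz in the variables $u_1,\ldots,u_p$ gives, for any real $h$,
\begin{equation}\label{eq:cs}
  \|\Psi\|_p^2\leq\|K_h\|_p\|K_f\|_p.
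\end{equation}
In (ii) we have $0\leq K_h(s,t)\leq\min(1,\gamma+2g(s))$, so $\|K_h\|_p\leq2\gamma$ and $\|\Psi\|_p\leq2\sqrt\gamma$. Markov's inequality gives the result.

In (i), the bounds \eqref{eq:rows} and \eqref{eq:sift} also hold for $h$. Since
\[
  1+K_{h-1}=K_h+(1-T_\beta h(s))+(1-T_\beta h(t)),
\]
we get $\|1+K_{h-1}\|_{300p}\leq1+27\eps$. Every moment of $K_{h-1}$ is an average of squares, and hence is nonnegative. Therefore
\[
  300^p\,\E K_{h-1}^p\leq\binom{300p}{p}\E K_{h-1}^p\leq\E(1+K_{h-1})^{300p}\leq3^p.
\]
Thus $\|K_{h-1}\|_p\leq1/100$. Applying \eqref{eq:cs} to $h-1$ and using \eqref{eq:rows}, we obtain $\|\Psi-1\|_p\leq1/8$. Markov's inequality again finishes the proof.
\end{proof}

A probability measure $\sigma$ is an \emph{$(H,d)$-piece over $g$} if there are a centre $x$ and a density $f$ with
\[
  \sigma(x+u)=f(u)\beta_g(u),\qquad0\leq f\leq H,\qquad\cM_{g,d}f\leq1+\eps.
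\]

\begin{lemma}[Decomposition]\label{lem:pieces}
Let $H,d\geq1$ and $0<\eta<1$, with $2H/\eta\leq e^r$, and let $g_0\geq e^{3r}g$ be gauges. Every probability measure $\mu\leq H\beta_g$ is the sum of a measure of mass at most $\eta$ and a nonnegative combination of $(2H/\eta,d)$-pieces over gauges in $\cR_{r^2d}(g_0)$.
\end{lemma}

\begin{proof}
These pieces form a compact set, so among their nonnegative combinations lying below $\mu$ there is one of largest mass. Write the remainder as $a\beta_g$, where $0\leq a\leq H$, and suppose $\beta_g(a)>\eta$. The numbers $m_j=\cM_{g_0,jd}\,a$ are nondecreasing and at most $H$, and
\[
  m_0\geq\beta_g*\beta_{g_0}(a)\geq\eta-2He^{-2r}\geq\eta/2.
\]
Hence $m_{j+1}\leq(1+\eps)m_j$ for some $j\leq r^2$. Let $g_1$ and $x$ attain the maximum $m_j$. Then $f(u)=a(x+u)/m_j$ is the density of a $(2H/\eta,d)$-piece over $g_1$ with centre $x$. This piece is supported where $a>0$, so a small multiple of it can be added to the combination. This contradicts maximality.
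\end{proof}

\begin{lemma}[Smoothing lemma]\label{lem:smoothing}
Let $\mu,\nu\leq e^r\beta_g$ be probability measures, and let $f:G\to[0,1]$ and $\psi:G\to[0,e^r]$. If
\[
  \mu*\nu(f)>4\,\mu*\nu(\psi)+e^{-r},
\]
then $\cM_{g,r^{150}}(f-\psi)>0$.
\end{lemma}

\begin{proof}
Suppose that $\cM_{g,r^{150}}(f-\psi)\leq0$. Put
\[
  F=f-4\psi,\qquad\eta=e^{-2r},\qquad\rho=r^3,\qquad H_i=e^r(4/\eta^2)^i\quad(0\leq i\leq2r),
\]
so that $F\leq1$ and $H_i\leq e^\rho$. Let $m_i$ be the supremum of $0$ and all numbers $\mu'*\nu'(F)$, where $g'\in\cR_{i\rho^{40}}(g)$ and $\mu',\nu'$ are translates of probability measures bounded by $H_i\beta_{g'}$. We show that, for $i<2r$,
\begin{equation}\label{eq:contract}
  m_i\leq\tfrac12m_{i+1}+O(\eta).
\end{equation}
Since $m_{2r}\leq1$, this gives $m_0<e^{-r}$, contrary to the hypothesis.

Take such $g',\mu',\nu'$, and use Lemma~\ref{lem:pieces} with parameter $\rho$. First decompose $\mu'$, with $g_0=e^{3\rho}g'$ and $d=\rho^{34}$. For each resulting piece $\sigma_1$, over a gauge $g_1$, decompose $\nu'$ with $g_0=e^{10\rho}g_1$ and $d=\rho^{30}$. Let $\sigma_2$ be a resulting piece, over $g_2\in\cR_{\rho^{33}}(g_1)$. The remainders contribute at most $2\eta$, so it is enough to bound $\sigma_1*\sigma_2(F)$ by the right side of \eqref{eq:contract}.

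Let $f_1,f_2$ be the densities of the two pieces, and let $x$ be the sum of their centres. Put $g_3=e^{\rho^4}g_2$ and $\beta_j=\beta_{g_j}$. Note that $g_3\in\cR_{(i+1)\rho^{40}}(g)\subseteq\cR_{r^{150}}(g)$. For independent $z\sim\beta_1$, $u\sim\beta_2$ and $s,t\sim\beta_3$, the law of $(z-u-s,u+t)$ is $e^{-9\rho}$-close to $\beta_1\times\beta_2$. Hence $\sigma_1*\sigma_2(F)\leq\E_zI(z)+\eta$, where
\[
  I(z)=\E_u\E_{s,t}\,f_1(z-u-s)f_2(u+t)F(x+z-s+t).
\]

For fixed $z$ and $u$, the inner expectation is the integral of $F$ against a convolution of two measures. Their masses are $T_{\beta_3}f_1(z-u)$ and $T_{\beta_3}f_2(u)$, both at most $1+\eps$. If either mass is below $\eta/2$, the integral is at most $\eta$. Otherwise the normalized measures are bounded by translates of $H_{i+1}\beta_3$. Thus for every $z$,
\[
  I(z)\leq2m_{i+1}+\eta.
\]

Call $z$ \emph{typical} if $T_{\beta_2}f_1(z)\geq1-10\eps$. This function of $z$ is at most $1+\eps$ and has mean at least $1-\eps$, so $z$ is typical with probability at least $3/4$. For typical $z$, both $h(v)=f_1(z-v)$ and $f_2$ are $(g_2,\rho)$-spread. In the notation of Lemma~\ref{lem:mixing}, we have $I(z)=\E_{s,t}\Psi(s,t)F(x+z-s+t)$. Since $\Psi F\leq2(f-\psi)$ whenever $|\Psi-1|\leq\frac12$, that lemma gives
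\[
  I(z)\leq2\,\E_{s,t}(f-\psi)(x+z-s+t)+e^{-10\rho}(e^{2\rho}+2e^r)\leq\eta.
\]
Averaging the two bounds for $I(z)$ proves \eqref{eq:contract}.
\end{proof}

\section{Covering the last layer of a chain}

In this section and the next, $k$ and $N$ are as in Theorem~\ref{thm:chain}. Put
\[
  L=\lceil\log k\rceil,\qquad\lambda=L^{-2},\qquad R=L^4,\qquad r=10R,\qquad D=r^{33},\qquad d=r^{150}.
\]
Thus $k^\lambda\leq e^{1/L}$, $e^{-\lambda R}=e^{-L^2}$ and $d^{15}\leq\log N\leq k$.

A function $F\geq0$ is \emph{$g$-smooth} if $F(x+t)\leq e^{g(t)}F(x)$ for all $x,t$. This property is preserved by translations, by nonnegative combinations, and by taking the minimum with $1$. For every $f\geq0$, the function $T_{\beta_g}f$ is $g$-smooth. A \emph{container over $g$} is a function $c:G\to[0,1]$ which is $g'$-smooth for some $g'\in\cR_D(g)$. It is then also a container over every gauge larger than $g$.

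Let $\pi$ be a probability measure. A \emph{cover} of a set $A$ over $g$, with respect to $\pi$, consists of containers $c_1,\ldots,c_K$ over $g$ and numbers $\delta_j$ with
\[
  \pi(c_j)\leq\delta_j,\qquad e^{-R}\leq\delta_j\leq k^{-10}.
\]
Its \emph{weight} and its \emph{uncovered set} are
\[
  W=\sum_j\delta_j^\lambda,\qquad E=\{x\in A:c_j(x)<1\text{ for all }j\}.
\]
It has \emph{error $\xi$} if $\pi(E)\leq\xi$. Multiplying every $\delta_j$ by $k^C$ multiplies the weight by at most $e^{C/L}$, a loss which we can afford $O(L)$ times.

A \emph{state} consists of a $k$-chain $A_0,\ldots,A_m$, a gauge $g$, and a cover of $A_m$ over $g$, with respect to $\beta_g$, with error $e^{-R}$. Its \emph{density} is $\alpha=\beta_g(A_0)$. It is \emph{admissible} if
\[
  \alpha\geq k^{-7},\qquad K<k^2,\qquad W\leq d^5,\qquad g\in\cR_{d^7}(0).
\]
Every gauge $g'$ in the next three proofs lies in $\cR_{2d^7}(0)$. Since $\beta_0$ is uniform, Lemma~\ref{lem:bohr}(iii) gives
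\begin{equation}\label{eq:atoms}
  \max_x\beta_{g'}(x)\leq e^{-2r}.
\end{equation}
This is our only use of the lower bound on $N$.

We first discard the largest containers and change coordinates so that midpoints become sums. For $y\in G$, put
\[
  U_i=\{u:y+2u\in A_i\},\qquad S_i=A_i-y.
\]
Both $(U_i)$ and $(S_i)$ are $k$-chains. Moreover, for $i<m$,
\begin{equation}\label{eq:sums}
  \text{any $k$ distinct elements of $U_i$ include two whose sum lies in $S_{i+1}$.}
\end{equation}

\begin{lemma}[Localization]\label{lem:local}
Take an admissible state with error $\xi\geq e^{-5R}$. There are $y\in G$ and $g'\in\cR_{d^6/2}(g)$ such that $\beta=\beta_{g'}$ satisfies $\beta(U_0)\geq\alpha/2$, and $S_m$ has a cover over $g'$, with respect to $\beta*\beta$, with the following properties. It has error $k^{11}\xi$, at most $K$ containers, weight at most $e^{10/L}W$, and all its numbers $\delta_j$ are at most $k^{-200}$.
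\end{lemma}

\begin{proof}
Let $c_j$ be $g_j$-smooth, where $g_j\in\cR_D(g)$, and let $J=\{j:\delta_j>k^{-210}\}$. Then $|J|\leq e^{210/L}W\leq2d^5$, so
\[
  g'=e^r\Bigl(g+\sum_{j\in J}g_j\Bigr)\in\cR_{d^6/2}(g).
\]
For independent $y\sim\beta_g$ and $u,u'\sim\beta$, the laws of $y+2u$ and $y+u+u'$ are $e^{-9R}$-close to $\beta_g$. By Markov's inequality, outside an event of probability $5k^{-8}$ we have, for all $j$,
\[
  T_{\beta*\beta}c_j(y)\leq k^{10}\delta_j,\qquad T_{\beta*\beta}1_E(y)\leq k^{10}\xi,\qquad c_j(y)<1/e.
\]
The mean of $\beta(U_0)$ over $y$ is at least $\alpha-e^{-9R}$. So some such $y$ has $\beta(U_0)\geq\alpha/2$.

If $j\in J$ and $c_j(y+v)=1$, then $g_j(v)>1$, and so $g'(v)>e^r$. These points $v$ have total $\beta*\beta$-measure at most $2ke^{-r}\leq\xi$. Hence the containers $c_j(y+\cdot)$ for $j\notin J$, with the numbers $k^{10}\delta_j$, form the required cover.
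\end{proof}

Next we give up one layer in exchange for a much smaller error.

\begin{lemma}[Covering lemma]\label{lem:covering}
From an admissible state of length $m\geq1$ one can obtain a state of length $m-1$ with error $e^{-5R}$. It has density at least $\alpha/2$, at most $K+k$ containers, weight at most $e^{36/L}W+2$, and gauge in $\cR_{d^6}(g)$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:local} with $\xi=e^{-R}$. From now on, $g,\beta,c_j,\delta_j,E$ refer to its output. We will cover $U_{m-1}$ with respect to $\beta$. Put $\xi'=k^{11}e^{-R}$ and
\[
  c_0=\min\Bigl(1,\ k^{-20}\Bigl(\frac{T_\beta1_E}{\xi'}+\sum_{j\geq1}\frac{T_\beta c_j}{\delta_j}\Bigr)\Bigr).
\]
This is a container with $\beta(c_0)\leq k^{-18}$. On the set $V=\{u\in U_{m-1}:c_0(u)<1\}$ we have
\begin{equation}\label{eq:V}
  T_\beta1_E\leq k^{20}\xi',\qquad T_\beta c_j\leq k^{20}\delta_j\quad(j\geq1).
\end{equation}

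In this proof, a \emph{piece} means an $(e^r,r^{30})$-piece supported on $V$, over a gauge $\tilde g\in\cR_D(g)$ with $\tilde g\geq e^{3r}g$. By Lemma~\ref{lem:pieces} with $\eta=\frac12$, every subset of $V$ of $\beta$-measure at least $e^{-6R}$ supports a piece. Let $\sigma$ be a piece, with centre $x$, density $f$ and Bohr measure $\tilde\beta=\beta_{\tilde g}$. Define the container
\[
  b_\sigma(v)=\min\bigl(1,\ k^8\,T_{\tilde\beta}1_E(x+v)\bigr).
\]
Since $\tilde\beta(fg)\leq ke^{-2r}<1$, there is $u$ with $x+u\in V$ and $g(u)\leq1$. Thus \eqref{eq:V} gives $T_\beta1_E(x)\leq ek^{20}\xi'$. As $\beta*\tilde\beta$ is $e^{-r}$-close to $\beta$, it follows that
\[
  \beta(b_\sigma)\leq k^{40}e^{-R}.
\]

We claim that the set
\[
  Z_\sigma=\{v:b_\sigma(v)<1,\ T_\sigma1_E(v)>k^{-3}\}
\]
satisfies $\beta(Z_\sigma)\leq e^{-r}$. Take $z\sim\beta$, and take $s,t$ from the Bohr measure of $e^{r^4}\tilde g$, all independently. The law of $v=z+s-t$ is $e^{-2r}$-close to $\beta$, and $\tilde g(s),\tilde g(t)\leq e^{-2r}$ outside an event of probability $e^{-2r}$. Put $h(u)=1_E(x+z+u)$. If these two bounds hold and $v\in Z_\sigma$, then
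\[
  \tilde\beta(h)\leq2k^{-8},\qquad
  \E_{u\sim\tilde\beta}h(u+s)f(u+t)\geq T_\sigma1_E(v)-2e^{-r}>\tfrac12k^{-3}.
\]
For each fixed $z$, this has probability at most $e^{-10r}$ by Lemma~\ref{lem:mixing}(ii). The claim follows.

Call $v$ \emph{compatible} with $\sigma$ if $T_\sigma1_E(v)\leq k^{-3}$ and $T_\sigma c_j(v)\leq k^{-5}$ for all $j\geq1$. In that case $T_\sigma1_{S_m}(v)\leq2k^{-3}$. For as long as possible, choose pieces $\sigma_1,\sigma_2,\ldots$, each supported on points compatible with all the earlier pieces. Suppose that $k$ pieces are chosen, and sample $u_i\sim\sigma_i$ independently. A given pair has its sum in $S_m$ with probability at most $2k^{-3}$, and is equal with probability at most $e^{-r}$, by \eqref{eq:atoms}. A union bound then contradicts \eqref{eq:sums}.

So the process stops with fewer than $k$ pieces. The points of $V$ compatible with all of them have measure less than $e^{-6R}$. Take the containers
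\[
  c_0,\qquad b_{\sigma_i},\qquad c_j'=\min\Bigl(1,\ k^5\sum_iT_{\sigma_i}c_j\Bigr)\quad(j\geq1),
\]
with the numbers $k^{-18}$, $k^{40}e^{-R}$ and $k^{26}\delta_j$ respectively. The last choice is valid because $\beta(T_{\sigma_i}c_j)=\sigma_i(T_\beta c_j)\leq k^{20}\delta_j$, by \eqref{eq:V}. An uncovered point of $U_{m-1}$ lies in $V$, and it is either compatible with every $\sigma_i$ or in some $Z_{\sigma_i}$. The uncovered set therefore has measure at most $e^{-6R}+ke^{-r}\leq e^{-5R}$. The weight is at most $1+ke^{40/L-L^2}+e^{36/L}W$. Thus $U_0,\ldots,U_{m-1}$, with this cover, is the required state.
\end{proof}

\section{Halving a chain}\label{sec:halving}

\begin{lemma}[Halving lemma]\label{lem:halving}
From an admissible state of length $m\geq1$ with error $e^{-5R}$ one can obtain a state of length at most $m/2$. It has density at least $\min(\alpha/2,k^{-4})$, at most $K+1$ containers, weight at most $e^{220/L}W+2L^3d^4$, and gauge in $\cR_{d^6}(g)$.
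\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:local} with $\xi=e^{-5R}$, and again let $g,\beta,c_j,\delta_j,E$ refer to its output. Let $c_j$ be $g_j$-smooth, where $g_j\in\cR_D(g)$. Put $a=\lfloor m/2\rfloor$ and
\[
  w_j=(k^{200}\delta_j)^\lambda\in[e^{-L^2},1],\qquad W'=\sum_jw_j\leq e^{210/L}W.
\]

We first assign a threshold to each container. Choose $\tau_j\in[k^{200}\delta_j,1]$ independently, so that $\tau_j^\lambda$ has constant density $L^{-3}$ on $[w_j,1)$ and takes the value $1$ with the remaining probability. The random variable $\sum_j(w_j\tau_j^{-\lambda}-w_j)$ is nonnegative, and its mean is at most
\[
  L^{-3}\sum_jw_j\log(1/w_j)\leq W'/L.
\]

Let $\ell=2r$. For $\mathbf v\in G^\ell$, let $\kappa=\kappa_{\mathbf v}$ be the law of $\sum_{i\in I}v_i$, where $I$ is a uniformly random subset of $\{1,\ldots,\ell\}$. For $x\in G$, put $z_j=z_j(x,\mathbf v)=T_\kappa c_j(x)$. Call $(x,\mathbf v)$ \emph{exceptional} if
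\[
  z_j\leq\tau_j\ \text{ for all }j,\qquad\text{but}\qquad\sum_jz_j^\lambda>W'+L^3d^4.
\]
The second condition does not involve the thresholds. When it holds, the first has probability
\[
  \prod_j\bigl(1-L^{-3}(z_j^\lambda-w_j)_+\bigr)\leq e^{-d^4}.
\]
Let $\beta_*$ be the Bohr measure of $e^{2d}g$. By Markov's inequality we can fix the thresholds so that
\begin{equation}\label{eq:thresholds}
  \sum_jw_j\tau_j^{-\lambda}\leq(1+3/L)W'
\end{equation}
and the exceptional pairs have $(\beta*\beta)\times\beta_*^\ell$-measure at most $3e^{-d^4}$. Then the set
\[
  Y=\bigl\{x:\beta_*^\ell\{\mathbf v:(x,\mathbf v)\text{ is exceptional}\}>e^{-d^3}\bigr\}
\]
satisfies $\beta*\beta(Y)\leq e^{-5R}$.

Put $g_0=g$ and $\gamma_0=k^{-10}$, and put $\gamma_j=k^{100}\delta_j/\tau_j$ for $j\geq1$. All these numbers lie in $[e^{-R},k^{-10}]$. For $j\geq0$, let $\mathcal F_j$ be the compact convex set of $g_j$-smooth functions $F\geq0$ with $\beta(F)\leq\gamma_j$. For a choice of $F_j\in\mathcal F_j$, consider
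\begin{equation}\label{eq:left}
  \{u\in U_a:F_j(u)<1\text{ for all }j\geq0\}.
\end{equation}
There are two possibilities.

\smallskip
\noindent\textbf{Case 1: for some choice, the set \eqref{eq:left} has $\beta$-measure at most $e^{-R}$.}
The containers $\min(1,F_j)$, with the numbers $\gamma_j$, cover $U_a$ with error $e^{-R}$. By \eqref{eq:thresholds}, the weight is at most $1+(1+3/L)W'$. So the first half $U_0,\ldots,U_a$ gives the required state.

\smallskip
\noindent\textbf{Case 2: for every choice, the set \eqref{eq:left} has $\beta$-measure greater than $e^{-R}$.}
We pass to the second half. Conditioning $\beta$ on \eqref{eq:left} gives a probability measure $\mu\leq e^R\beta$ on $U_a$ with $\sum_j\mu(F_j)\leq k^2$. By the minimax theorem, one such $\mu$ works for all choices of the $F_j$ at once. Hence
\[
  \mu(F)\leq k^2\beta(F)/\gamma_j\qquad\text{for every $g_j$-smooth }F\geq0.
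\]
Apply this to the $g_j$-smooth function $T_\mu c_j$, and then to the $g_0$-smooth function $T_\beta c_j$. We obtain
\[
  \mu*\mu(c_j)\leq\frac{k^2}{\gamma_j}\,\mu(T_\beta c_j)\leq\frac{k^4\delta_j}{\gamma_0\gamma_j}=k^{-86}\tau_j.
\]
Also $\mu*\mu(E\cup Y)\leq e^{2R}\beta*\beta(E\cup Y)\leq e^{-2R}$. On the other hand, sampling $k$ points from $\mu$ and using \eqref{eq:sums} and \eqref{eq:atoms} gives $\binom k2(\mu*\mu(S_{a+1})+e^{-r})\geq1$. So $\mu*\mu(S_{a+1})\geq k^{-2}$.

The function
\[
  \psi=k^{-3}+k^{-6}e^{2R}1_{E\cup Y}+k^{80}\sum_j\frac{c_j}{\tau_j}
\]
is at most $e^r$ and has $\mu*\mu(\psi)\leq2k^{-3}$. Lemma~\ref{lem:smoothing} now gives $g'=\omega g+h\in\cR_d(g)$ and a translate $\nu$ of $\beta_{g'}$ with $\nu(S_{a+1})>\nu(\psi)$. In particular,
\begin{equation}\label{eq:nu}
  \nu(S_{a+1})\geq k^{-3},\qquad\nu(c_j)\leq k^{-80}\tau_j,\qquad\nu(E\cup Y)\leq k^6e^{-2R}.
\end{equation}

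It remains to control the weight. Since $\nu$ depends on the thresholds, we do this through the measures $\kappa$. Put
\[
  \tilde g=e^{2d}g+e^dh\geq e^dg',\qquad\bar g=e^d\tilde g\in\cR_{3d}(g),
\]
and let $\tilde\beta,\bar\beta$ be their Bohr measures. Lemma~\ref{lem:bohr}(iii) gives $\tilde\beta\leq e^{3d^2}\beta_*$. Sample $x\sim\nu$ and $\mathbf v\sim\tilde\beta^\ell$ independently. By the definition of $Y$,
\begin{equation}\label{eq:exceptional}
  \PP\bigl((x,\mathbf v)\text{ is exceptional}\bigr)\leq\nu(Y)+e^{3d^2\ell-d^3}\leq e^{-R}.
\end{equation}
Next sample $t\sim\kappa_{\mathbf v}$ and $t'\sim\bar\beta$. Then $\E(g'(t)+g'(t'))\leq(\ell+1)ke^{-d}\leq e^{-r}$, so the laws of $x+t$ and $x+t+t'$ are $2e^{-r}$-close to $\nu$.

We claim that every $c:G\to[0,1]$ satisfies
\begin{equation}\label{eq:cube}
  \E_{x,\mathbf v}\,|T_\kappa c(x)-T_{\kappa*\bar\beta}c(x)|\leq e^{-2R}.
\end{equation}
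Fix $\theta\in G$, and let $\tilde b,\bar b\in[0,1]$ be the Fourier coefficients of $\tilde\beta,\bar\beta$ at $\theta$. If $\tilde b\leq\frac12$, then
\[
  \E_{\mathbf v}|\widehat\kappa(\theta)|^2=\Bigl(\frac{1+\tilde b}{2}\Bigr)^\ell\leq(3/4)^{2r}\leq e^{-5R}.
\]
If $\tilde b>\frac12$, then $1-\bar b\leq4ke^{-d}$, because $\tilde\beta*\bar\beta$ is $2ke^{-d}$-close to $\tilde\beta$. In both cases $\E_{\mathbf v}|\widehat\kappa(\theta)(1-\bar b)|^2\leq e^{-5R}$. The function $f=c\sqrt\nu$ has $\sum_yf(y)^2\leq1$, so Parseval and Cauchy--Schwarz give
\[
  \E_{\mathbf v}\sum_y\sqrt{\nu(y)}\,|T_\kappa f(y)-T_{\kappa*\bar\beta}f(y)|\leq e^{-5R/2}.
\]
Moreover, for every $u\in G$,
\[
  \sum_y\bigl|\sqrt{\nu(y)}f(y+u)-\nu(y)c(y+u)\bigr|\leq\sum_y|\nu(y+u)-\nu(y)|\leq2g'(u).
\]
Taking $u=t$ and $u=t+t'$ bounds the left side of \eqref{eq:cube} by $e^{-5R/2}+4e^{-r}$. This proves the claim.

By \eqref{eq:nu}, \eqref{eq:exceptional}, \eqref{eq:cube} and Markov's inequality, the following all hold outside an event of probability $k^{-7}$:
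\begin{enumerate}[label=\textup{(\alph*)}]
\item the pair $(x,\mathbf v)$ is not exceptional;
\item $z_j\leq k^{-70}\tau_j$ for all $j$;
\item $T_{\bar\beta}c_j(x+t)\leq k^{10}\,T_{\kappa*\bar\beta}c_j(x)\leq k^{10}(z_j+e^{-R})$ for all $j$;
\item $T_{\bar\beta}1_E(x+t)\leq e^{-R}$.
\end{enumerate}
The mean of $T_{\bar\beta}1_{S_{a+1}}(x+t)$ is at least $k^{-3}-2e^{-r}$. We can therefore fix an outcome satisfying (a)--(d) for which this quantity is at least $k^{-4}$.

Take the chain $S_i-x-t$ for $a<i\leq m$, the gauge $\bar g$, and the containers $c_j(x+t+\cdot)$ with the numbers $\delta_j'=k^{10}(z_j+e^{-R})$. By (b)--(d), this is a state, and its density is at least $k^{-4}$. By (a) and (b), we have $\sum_jz_j^\lambda\leq W'+L^3d^4$. Its weight is therefore at most
\[
  e^{10/L}\bigl(W'+L^3d^4+k^2e^{-L^2}\bigr)\leq e^{220/L}W+2L^3d^4.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:chain}]
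Suppose that $A_m=\varnothing$. The chain, the zero gauge and the empty cover then form an admissible state. Apply Lemmas~\ref{lem:covering} and~\ref{lem:halving} alternately, stopping when the length is $0$. Each lemma is used at most $\log_2k+1\leq2L$ times.

Every state reached is admissible. Indeed, its density is at least $k^{-4}4^{-\log_2k-1}\geq k^{-7}$, and it has at most $2L(k+1)<k^2$ containers. Its gauge lies in $\cR_{4Ld^6}(0)\subseteq\cR_{d^7}(0)$. Each step multiplies the weight by at most $e^{220/L}$ and adds at most $2L^3d^4$, so the weight is $O(L^4d^4)$, which is less than $d^5$.

In the final state the first layer is also the last. Its cover gives
\[
  k^{-7}\leq\alpha\leq\sum_j\delta_j+e^{-R}\leq k^{-8}+e^{-R},
\]
which is a contradiction.
\end{proof}

\section{The lower bound}\label{sec:lower}

We use the following facts about a finite nonempty set $X\subseteq\R$ and a parameter $K\geq2$.
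\begin{enumerate}[label=\textup{(\roman*)}]
\item (Balog--Szemer\'edi--Gowers; see \cite[Section 2.5]{TV}.) If $x_1+x_2=x_3+x_4$ has at least $|X|^3/K$ solutions in $X$, then some $X'\subseteq X$ has $|X'|\geq K^{-O(1)}|X|$ and $|X'+X'|\leq K^{O(1)}|X'|$.
\item (Pl\"unnecke--Ruzsa; see \cite[Section 6.5]{TV}.) If $|X+X|\leq K|X|$, then $|3X-2X|\leq K^5|X|$.
\item (Sanders \cite[Theorem 1.1]{SanBR}.) If $|X+X|\leq K|X|$, then $2X-2X$ contains a proper generalized arithmetic progression of dimension $O(\log^6K)$ and size at least $\exp(-O(\log^7K))|X|$.
\end{enumerate}
Here $2X$ and $3X$ are iterated sumsets. We write $q\cdot X$ for a dilate.

Let $s$ be large, and put $n=\lceil\exp((\log s)^{9008})\rceil$. We show that every set of at least $2n$ real numbers has a sum-avoiding subset of size $s$. This gives Theorem~\ref{thm:main} with $c=10^{-4}$.

After changing signs if necessary, the set has at least $n$ positive elements. Let $A$ consist of the $n$ largest. If a sum of two elements of $A$ lies in the original set, then it lies in $A$. So it is enough to find a set of size $s$ which is sum-avoiding in $A$. Suppose that there is none.

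\subsection{A dense progression}
Every $s$ elements of $A$ include a pair with sum in $A$. By double counting there are at least $n^2/s^2$ such pairs, so by Cauchy--Schwarz the equation $x_1+x_2=x_3+x_4$ has at least $n^3/s^4$ solutions in $A$. By (i), some $X\subseteq A$ has $|X|\geq s^{-O(1)}n$ and $|X+X|\leq s^{O(1)}|X|$.

The progression supplied by (iii) has size at least $\sqrt n$. Its longest side gives an arithmetic progression $P\subseteq2X-2X$ whose length $M$ satisfies
\[
  \log M\gg(\log s)^{9002}.
\]
By (ii), we have $|X-P|\leq s^{O(1)}|X|$, and in particular $M\leq n^2$. Since
\[
  \sum_{y\in X-P}|X\cap(y+P)|=|X|M,
\]
some translate of $P$ contains at least $s^{-O(1)}M$ elements of $A$. Let $x_0>0$ be the least of these, and let $q>0$ be the common difference of $P$. Then
\[
  Q=\{x_0+tq:1\leq t\leq M\}
\]
satisfies $|A\cap Q|\geq s^{-O(1)}M$ and $\max Q\leq M\min Q$.

\subsection{An empty dilate}
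For each $x\in A$ there is $x'\in A\cap[x,2x)$ such that $(x',x'+x/n]$ contains no element of $A$. To find it, start at $x$ and move upwards through $A$ in steps of size at most $x/n$ for as long as possible; there are fewer than $n$ steps.

Suppose that $x_1,\ldots,x_s\in A$ satisfy $x_i\geq2nx_{i+1}$. For $i<j$ we have $x_j'<x_i/n$, so $x_i'+x_j'\notin A$. Then $\{x_1',\ldots,x_s'\}$ is a sum-avoiding set of size $s$, which is impossible. It follows that $A$ meets only $O(s\log n)$ of the intervals $[2^j,2^{j+1})$.

Each of these intervals meets $2^m\cdot Q$ for only $O(\log n)$ integers $m$. Hence there is an integer $0\leq m\leq s^2$ with
\[
  A\cap(2^m\cdot Q)=\varnothing.
\]

\subsection{The chain}
Put $N=2M+1$. For $0\leq i\leq m$, let
\[
  A_i=\{1\leq t\leq M:2^i(x_0+tq)\in A\},
\]
viewed as a subset of $\Z/N\Z$. Any $2s$ elements of $A_i$ include $s$ of the same parity. Two of those, $t\neq t'$, satisfy
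\[
  2^i(x_0+tq)+2^i(x_0+t'q)=2^{i+1}\Bigl(x_0+\frac{t+t'}2\,q\Bigr)\in A,
\]
and so $(t+t')/2\in A_{i+1}$ if $i<m$.

Let $k=s^C$, where $C$ is a sufficiently large absolute integer. Then $A_0,\ldots,A_m$ is a $k$-chain with $m\leq k$ and $|A_0|\geq N/k$. For large $s$ we also have $(\log k)^{9001}\leq\log N\leq k$. But $A_m=\varnothing$, contrary to Theorem~\ref{thm:chain}. This proves Theorem~\ref{thm:main}.\qed

\section{Sharpness}

We recall Ruzsa's construction \cite{Ruz}. For an integer $d\geq1$, put $m=d4^d$ and
\[
  A=\{2^i(1,x):0\leq i\leq m,\ x\in\Z^d,\ |x|^2\leq m-i\}\subseteq\Z^{d+1}.
\]
Then $|A|\geq2^{d^2}$. If $x\neq x'$ are congruent modulo $2$ and $|x|^2,|x'|^2\leq m-i$, their midpoint is a lattice point of squared length at most $m-i-1$. In that case $2^i(1,x)+2^i(1,x')\in A$. A sum-avoiding subset therefore has at most $2^d$ points for each $i$, and so at most $2^d(m+1)=e^{O(d)}$ points in all.

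Take $d=\lceil\sqrt{\log_2n}\,\rceil$. Map $A$ injectively into the positive integers by a linear form, and keep the $n$ largest values. This gives $\phi(n)\leq\exp(O(\sqrt{\log n}))$.

Thus Theorem~\ref{thm:main} fails for every $c>1/2$, and
\[
  \log\log\phi(n)\asymp\log\log n.
\]
We have not determined the best exponent. In particular, it remains open whether $\log\phi(n)=(\log n)^{1/2+o(1)}$.

\end{document}
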